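\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Prob}{Problem}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\partial}

\begin{document}
\title{Two-dimensional metrics admitting deformations that preserve the geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth Riemannian metric on the $2$-sphere, every non-flat metric on the $2$-torus and every non-round metric on the projective plane can be deformed, with arbitrarily many essential parameters, without changing its geodesic flow up to smooth time-preserving conjugacy. This solves the conjugacy rigidity problem for these three surfaces.
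\end{abstract}

\section{Introduction}

\subsection{Main definitions and results}\label{intro}

Throughout, $M$ is a closed connected surface, and all metrics are Riemannian and $C^\infty$.

To what extent do geodesics determine a metric? Beltrami and Lie compared the geodesics of two metrics by means of point transformations. In that setting the answer is known, and the flexible metrics are very special. By Dini \cite{Dini}, a metric that shares its geodesics with a nonproportional metric has the Liouville form near generic points. The metrics whose geodesics admit an infinitesimal point transformation were found in \cite{BMM,Mat}, see also \cite{MMS}. We consider the same question when transformations of the phase space are allowed.

\begin{Def}
Two geodesic flows are \emph{conjugate} if a diffeomorphism of the unit cotangent bundles takes one to the other, preserving time. A metric $g$ on $M$ is \emph{rigid} if every metric on $M$ whose geodesic flow is conjugate to that of $g$ is isometric to $g$.
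\end{Def}

The following is the conjugacy rigidity problem, see the survey \cite{Cr2}.

\begin{Prob}
Find all rigid metrics on $M$.
\end{Prob}

Negatively curved surfaces and flat tori are rigid \cite{Cr1,Otal}, while the round sphere is not, because of Zoll metrics. We show that on surfaces of nonnegative Euler characteristic the behaviour of the round sphere is the rule.

Write $H_g(\xi)=|\xi|_g^2$ for $\xi\in T^*M$, and let $\theta$ be the Liouville $1$-form.

\begin{Def}
A \emph{canonical deformation} of $g$ is a smooth family of metrics $g_s$, with $s$ in a ball $B\subset\R^N$ centred at $0$, together with a smooth family of diffeomorphisms $\phi_s$ of $T^*M\setminus 0$, such that
$$
g_0=g,\qquad \phi_0=\mathrm{id},\qquad \phi_s^*\theta=\theta,\qquad H_{g_s}\circ\phi_s=H_g .
$$
\end{Def}

The maps $\phi_s$ conjugate the geodesic flows. So the metrics $g_s$ have the same area and the same entropy, and their closed geodesics correspond bijectively, with the same lengths, free homotopy classes and Poincar\'e maps.

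We call $g$ \emph{exceptional} if it is a metric of constant curvature on $\R P^2$, a flat metric on $T^2$, or a metric on the Klein bottle with a nonzero Killing vector field. No metric on $S^2$ is exceptional.

\begin{Th}\label{main}
Let $\chi(M)\ge0$ and let $g$ be a non-exceptional metric on $M$. For every $k\ge1$ there is a canonical deformation $g_s$, $s\in B\subset\R^{k+6}$, of $g$ by metrics conformal to $g$, with the following property: every neighbourhood of $0$ in $B$ contains a $k$-dimensional submanifold that parametrizes pairwise non-isometric metrics. If $g$ is real-analytic, the deformation can be chosen real-analytic.
\end{Th}

\begin{Cor}\label{cor}
No metric on $S^2$ is rigid. A metric on $T^2$ is rigid if and only if it is flat. A metric on $\R P^2$ is rigid if and only if it has constant curvature.
\end{Cor}

\begin{Rem}
Theorem \ref{main} assumes no symmetry and no integrability. It applies to every smooth ovaloid, to bumpy metrics and to metrics of positive entropy. In particular, a generic metric on $S^2$ or $T^2$ is not determined by its length spectrum (on $T^2$, even by the marked one), not even among nearby conformal metrics of the same area. We do not decide which Klein bottles with a Killing vector field are rigid, and we prove nothing about $\chi(M)<0$.
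\end{Rem}

The deformations are solutions of an evolution equation, which we now write down. Suppose first that $M$ is $S^2$ or $T^2$. In a conformal coordinate $z$ we write
$$
g=4\Lambda\,|dz|^2,\qquad \theta=p\,dz+\bar p\,d\bar z,\qquad\text{so that}\quad H_g=p\bar p/\Lambda .
$$
Let $L=T^{1,0}M$. A section $a$ of $L^k$ is the same as a function $a\,p^k$ on $T^*M$. Let $\HH_n$ be the space of holomorphic sections of $L^n$. Its complex dimension is $2n+1$ on the sphere and $1$ on the torus. Put
$$
\HH=\HH_1\oplus\HH_3\oplus\HH_5\oplus\cdots\qquad\text{(finite sums)}.
$$
For a section $a$ of $L^k$, the expression
$$
D_ka=\Lambda a_z+k\Lambda_z a=\Lambda^{1-k}(\Lambda^ka)_z
$$
is a well-defined $(0,1)$-form with values in $L^{k-2}$.

Fix a metric $g_*$ of constant curvature conformal to $g$. Let $R_k$ be the inverse of $\bar\p$ on $L^k$ defined by $g_*$. It maps the image of $\bar\p$ to the orthogonal complement of the kernel, and it vanishes on the orthogonal complement of the image.

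Given $\alpha=\sum\alpha_k\in\HH$, define sections $a_k$ of $L^k$, for odd $k\ge1$, by descending induction:
\begin{equation}\label{rec}
a_k=0\ \text{ for large }k,\qquad a_k=\alpha_k-R_k\bigl(D_{k+2}a_{k+2}\bigr).
\end{equation}
Finally, put $h_\alpha=(\Lambda a_1)_z$. The equation is
\begin{equation}\label{flow}
\p_t\Lambda=\NN_\alpha(\Lambda):=-h_\alpha-\overline{h_\alpha}.
\end{equation}

For orientable $M$ we set $\HH(M)=\HH$. If $M$ is not orientable, we lift $g$ and $g_*$ to the orientation cover, with deck transformation $\tau$. Then $\HH(M)\subset\HH$ consists of those $\alpha$ for which $f=\sum\alpha_kp^k$ satisfies $f\circ\tau=\bar f$. Its intersection with each $\HH_n$ is a real form of $\HH_n$.

\begin{Th}\label{exist}
Let $g$ be any metric on $M$, $\chi(M)\ge 0$, with conformal factor $\Lambda^0$. Let $\alpha^1,\dots,\alpha^N\in\HH(M)$ and $\alpha(s)=\sum s_i\alpha^i$. For some $t_0>0$, equation \eqref{flow} with $\alpha=\alpha(s)$ and initial value $\Lambda^0$ has a positive solution $\Lambda(t,s)$, smooth on $M\times\{|t|\le t_0\}\times\{|s|<1\}$. For each fixed $t$, the corresponding metrics form a canonical deformation of $g$. If $g$ is real-analytic, the solution can be chosen real-analytic.
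\end{Th}

\begin{Th}\label{rank}
If $g$ is not exceptional, the real-linear map $\alpha\mapsto\NN_\alpha(\Lambda^0)$ on $\HH(M)$ has infinite rank.
\end{Th}

\subsection{New ideas compared with earlier work}

The known rigidity results concern mainly metrics without conjugate points. Besides \cite{Cr1,Otal}, we mention the infinitesimal theorem of Guillemin and Kazhdan \cite{GK} and the rigidity within the class of Anosov surfaces \cite{GLP}.

As far as we know, all earlier non-rigid surfaces are special in one of two ways. The first kind are Zoll spheres. Their flows are conjugate to that of the round sphere by an argument of Weinstein, see \cite{Besse}, and they were constructed in abundance by Guillemin \cite{Gui} and by LeBrun and Mason \cite{LM}. The second kind have a Killing vector field or a quadratic integral, at least on an open set, so that a function of one variable can be rearranged. See \cite{CK}, and the study of spheres of revolution by Abbondandolo and Mazzucchelli \cite{AM}.

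Our starting point is the linear system for an integral polynomial in momenta. In degree two this system underlies the solution of Lie's problem in \cite{Mat}. Its first equation gives the Birkhoff--Kolokoltsov form, see \cite{Kol} and the appendix of \cite{Mat}. For a generic metric the system has no nontrivial solution. But if $\chi(M)\ge0$ and the degree is odd, then for \emph{every} metric all its equations except the last can be solved. We use the error in the last equation as the velocity of a deformation.

On the torus the resulting equations are known. For $\alpha=1\in\HH_3$, equation \eqref{flow} reads
$$
\Lambda_t=-(\Lambda w)_z-(\Lambda\bar w)_{\bar z},\qquad w_{\bar z}=-3\Lambda_z .
$$
This is the dispersionless Veselov--Novikov equation \cite{Kri}, and other $\alpha$ give its hierarchy. Konopelchenko and Moro \cite{KM} derived it as a deformation of the eikonal equation. Taimanov \cite{Tai} related its stationary solutions to polynomial integrals. Agapov, Bialy and Mironov \cite{ABM} used a commuting flow of a related system, and the Cauchy--Kovalevskaya theorem, to deform Liouville metrics into magnetic systems integrable on one energy level. The splitting of the geodesic vector field in \S\ref{general} and the homogeneous Hamiltonian in \S\ref{conj} are as in \cite{GK}. The fractional power in Lemma \ref{solv} is the usual device from the theory of Lax equations.

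Three points are, to our knowledge, new. The hierarchy has a counterpart on the sphere and on the projective plane. Its Cauchy problem can be solved for all smooth data, because a parity argument makes the linearized operator skew-adjoint to leading order. And it moves every non-exceptional metric in infinitely many directions.

\section{Schema of the proof of Theorem \ref{main}}

In \S\ref{general} we fix notation. In \S\ref{ladder} we explain what the recursion \eqref{rec} achieves. In \S\ref{reduce} we deduce Theorem \ref{main} and Corollary \ref{cor} from Theorems \ref{exist} and \ref{rank}. These two theorems are proved in Sections \ref{s3} and \ref{s4}. If $M$ is not orientable, all calculations take place on the orientation cover.

\subsection{General theory}\label{general}

The Poisson bracket is
$$
\{A,B\}=A_pB_z-A_zB_p+A_{\bar p}B_{\bar z}-A_{\bar z}B_{\bar p},
$$
and along the Hamiltonian flow of $A$ we have $\dot B=\{A,B\}$.

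On the unit cotangent bundle $\Sigma=\{p\bar p=\Lambda\}$ we eliminate $\bar p=\Lambda/p$. A function polynomial in momenta then becomes a Laurent polynomial in $p$. On $\Sigma$ we have $\{H_g,B\}=\Lambda^{-1}XB$, where
\begin{equation}\label{X}
X=p\,\p_{\bar z}+\frac{\Lambda}{p}\,\p_z+\Lambda_z\,\p_p,\qquad
X(ap^k)=a_{\bar z}\,p^{k+1}+(D_ka)\,p^{k-1}\quad(k\in\mathbb Z).
\end{equation}
As a vector field on $\Sigma$, $X$ is real.

A \emph{polynomial integral} is a Laurent polynomial $F$ in $p$, with smooth complex coefficients, such that $XF=0$. This identity then holds for all $p\in\C\setminus 0$. By \eqref{X}, the top coefficient of $F$ is holomorphic. On the torus we use a flat coordinate $z$, so there the top coefficient is constant.

\subsection{All equations except the last one can be solved}\label{ladder}

\begin{Lemma}\label{solv}
For every $\Lambda$ and $\alpha\in\HH$, the polynomial $u_\alpha=\sum_k a_kp^k$ given by \eqref{rec} satisfies
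\begin{equation}\label{Xu}
Xu_\alpha=h_\alpha .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{X},
$$
Xu_\alpha=\sum_{k\ge1}\bigl((a_k)_{\bar z}+D_{k+2}a_{k+2}\bigr)p^{k+1}+D_1a_1,
$$
and $D_1a_1=h_\alpha$. So we must show that $D_ka_k$ lies in the image of $\bar\p$ for every odd $k\ge3$. On the sphere this is automatic, since $H^1(S^2,L^{k-2})=0$.

On the torus we must show that $D_ka_k$ has mean zero. By linearity we may take $\alpha=1\in\HH_n$. Let $3\le k\le n$, and assume the claim for all larger indices. Then $G=p^n+\dots+a_kp^k$ satisfies $XG=(D_ka_k)p^{k-1}$. Put $\nu=(n-k+1)/n>0$ and consider the formal Laurent series in $1/p$
$$
G^\nu=p^{\,n-k+1}\bigl(1+O(p^{-2})\bigr)=\sum_j\varphi_jp^j .
$$
Since $X$ is a derivation, $XG^\nu=\nu G^{\nu-1}XG=\nu D_ka_k+O(p^{-2})$. On the other hand, by \eqref{X} the coefficient of $p^0$ in $XG^\nu$ is $(\varphi_{-1})_{\bar z}+(\Lambda\varphi_1)_z$. This has mean zero.
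\end{proof}

\begin{Rem}\label{tau}
Let $M$ be non-orientable and let $\Lambda$ be $\tau$-invariant. The antilinear involution $f\mapsto\overline{f\circ\tau}$ commutes with each step of \eqref{rec}. Hence for $\alpha\in\HH(M)$ we have $u_\alpha\circ\tau=\overline{u_\alpha}$, and both $u_\alpha+\overline{u_\alpha}$ and $\NN_\alpha(\Lambda)$ are $\tau$-invariant.
\end{Rem}

\subsection{How to reduce Theorem \ref{main} to Theorems \ref{exist} and \ref{rank}}\label{reduce}

Put $N=k+6$. By Theorem \ref{rank}, there are $\alpha^1,\dots,\alpha^N\in\HH(M)$ such that the $\NN_{\alpha^i}(\Lambda^0)$ are linearly independent. Let $\Lambda(t,s)$ be given by Theorem \ref{exist}.

Since $\NN_\alpha$ is linear in $\alpha$, we have $\Lambda(t,0)=\Lambda^0$ and $\p_{s_i}\Lambda(t,0)=t\,\NN_{\alpha^i}(\Lambda^0)$. So the metrics $g_s$ with conformal factors $\Lambda(t_0,s)$ form a canonical deformation, and $s\mapsto g_s$ is an immersion near $0$. It remains to apply the following lemma.

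\begin{Lemma}
Let $s\mapsto g_s$ be a smooth immersion of a neighbourhood of $0\in\R^N$ into a conformal class on $M$. Then every neighbourhood of $0$ contains a submanifold of dimension at least $N-6$ that parametrizes pairwise non-isometric metrics.
\end{Lemma}

\begin{proof}
Let $\mathcal G$ be the group of all conformal transformations of $M$. It is a unimodular Lie group of dimension at most $6$, and it is compact unless $M=S^2$. Two metrics of the class are isometric exactly when they lie in one $\mathcal G$-orbit. We restrict $s$ to a small closed ball and construct smooth invariants that separate the orbits.

If $\mathcal G$ is compact, put $\kappa\equiv1$. If $M=S^2\subset\R^3$, let $m(g')$ be the centre of mass of the area measure of a metric $g'$. As $\gamma\to\infty$ in $\mathcal G$, we have $|m(\gamma^*g_s)|\to1$ uniformly in $s$. Put $\kappa(g')=\psi(m(g'))$, where $\psi\ge0$ is smooth, compactly supported in the open unit ball, and positive at all the points $m(g_s)$.

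For a polynomial $P$ in finitely many point values of the conformal factor, set
$$
I_P(s)=\int_{\mathcal G}\kappa(\gamma^*g_s)\,P(\gamma^*g_s)\,d\gamma .
$$
This is smooth in $s$ and depends only on the orbit of $g_s$. It is the integral of $P$ against a nonzero positive measure carried by a compact subset of that orbit. For different orbits these compact sets are disjoint. So, by the Stone--Weierstrass theorem, the functions $I_P$ separate the orbits.

In a given neighbourhood of $0$, choose a point $s^*$ at which the span of all the $dI_P$ has maximal dimension $r$. Choose $r$ of the invariants with independent differentials at $s^*$. Near $s^*$, their common level set $S$ through $s^*$ is a connected manifold of dimension $N-r$ on which all the $I_P$ are constant. Thus the metrics $g_s$, $s\in S$, lie in one orbit.

Since $s\mapsto g_s$ is an immersion, some $N-r$ point values of the conformal factor are local coordinates on $S$. The same point values of $\gamma^*g_{s^*}$ define a smooth map $\mathcal G\to\R^{N-r}$, whose image therefore has interior points. By Sard's theorem, $N-r\le6$. On a small $r$-dimensional disc transversal to $S$ the chosen invariants are coordinates, so the metrics of this disc are pairwise non-isometric.
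\end{proof}

This proves Theorem \ref{main} and the non-rigidity statements of Corollary \ref{cor}. Flat tori are rigid by Croke \cite{Cr1}. For the projective plane we use the theorem of Pries \cite{Pries}:
\begin{equation}\label{pries}
\textit{a metric on $\R P^2$ all of whose geodesics are closed has constant curvature.}
\end{equation}
The value of the curvature is determined by the period of the flow, so these metrics are rigid.

\section{Proof of Theorem \ref{exist}}\label{s3}

\subsection{Solutions of \eqref{flow} have conjugate geodesic flows}\label{conj}

Let $\Lambda(t,s)$ be a smooth positive solution. Let $H_t$, $\Sigma_t$ and $u_t$ be the corresponding Hamiltonian, unit cotangent bundle and polynomial $u_{\alpha(s)}$. Let $G_t$ be the function on $T^*M\setminus0$ that is positively homogeneous of degree one and equals $u_t+\overline{u_t}$ on $\Sigma_t$.

On $\Sigma_t$, equations \eqref{Xu} and \eqref{flow} give
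$$
\{H_t,G_t\}=\frac{h_\alpha+\overline{h_\alpha}}{\Lambda}=-\frac{\p_t\Lambda}{\Lambda}=\p_tH_t .
$$
Both $\{H_t,G_t\}$ and $\p_tH_t$ are homogeneous of degree two. Hence
\begin{equation}\label{lax}
\p_tH_t+\{G_t,H_t\}=0\qquad\text{on }T^*M\setminus0 .
\end{equation}

Let $\phi_t$ be the flow of the time-dependent Hamiltonian $G_t$. It commutes with dilations, so by compactness of $M$ it exists for $|t|\le t_0$. It preserves $\theta$ because $G_t$ is homogeneous of degree one. By \eqref{lax}, $H_t\circ\phi_t=H_0$.

The flow depends smoothly on $s$, is the identity for $s=0$, and is analytic if $\Lambda(t,s)$ is. In the non-orientable case it commutes with $\tau$ by Remark \ref{tau}. So it remains to construct the solution.

\subsection{The linearized operator is skew-adjoint to leading order}

We identify $\Lambda$ with a function by means of $g_*$, and take all $L^2$-products with respect to $g_*$. Let $Z_1,Z_2,\dots$ be a basis of the Killing vector fields of $g_*$, acting on sections by Lie derivatives. They span every tangent space. So the Sobolev norm $\|\cdot\|_m$ can be defined using words of length at most $m$ in the $Z_i$.

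From now on $\alpha$ stays in a bounded subset of $\HH_1\oplus\dots\oplus\HH_n$, and $C$ denotes constants independent of $\Lambda$.

The operator $R_k$ is a classical pseudodifferential operator of order $-1$ commuting with the $Z_i$. Hence the bilinear map
\begin{equation}\label{bil}
(\Lambda,a)\mapsto R_{k-2}\bigl(\Lambda a_z+k\Lambda_za\bigr)
\end{equation}
obeys the Leibniz rule with respect to the $Z_i$. Since $\dim M=2$, it is bounded
$$
H^m\times H^m\to H^m\ \ (m\ge2),\qquad H^1\times H^3\to H^1,\qquad H^3\times H^1\to H^1 .
$$
The same is true of the pointwise product.

By \eqref{rec}, $\NN_\alpha(\Lambda)$ is a finite sum of terms $Q(\alpha;\Lambda,\dots,\Lambda)$. Each $Q$ is a real-multilinear map obeying the Leibniz rule. It is obtained by composing maps \eqref{bil}, one product and one derivative, and taking the real part. Consequently, for every choice of the index $i$,
\begin{equation}\label{multi}
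\|Q(\alpha;v_1,\dots,v_l)\|_0\le C\,\|v_i\|_1\prod_{j\ne i}\|v_j\|_3 .
\end{equation}

Denote by $\NN'_\alpha(\Lambda)$ the derivative of $\NN_\alpha$ at $\Lambda$.

\begin{Lemma}\label{skew}
There is $m_0$ such that for all smooth real $\Lambda$ and $v$
$$
\bigl|\langle \NN'_\alpha(\Lambda)v,v\rangle\bigr|\le C\,(1+\|\Lambda\|_{m_0})^C\,\|v\|_0^2 .
$$
\end{Lemma}

\begin{proof}
Let $b_k$ be the derivative of $a_k$ in the direction $v$. By \eqref{rec},
$$
b_k=-R_k\Bigl(\Lambda (b_{k+2})_z+(k+2)\Lambda_zb_{k+2}+v\,(a_{k+2})_z+(k+2)\,v_z\,a_{k+2}\Bigr).
$$
The symbols of $\p_z$ and $\p_{\bar z}$ are $ip$ and $i\bar p$. By descending induction, $v\mapsto b_k$ is a classical pseudodifferential operator of order $0$, with principal symbol
$$
\sigma_k=-\frac{p}{\bar p}\,\bigl(\Lambda\sigma_{k+2}+(k+2)\,a_{k+2}\bigr).
$$
In particular, every $\sigma_k$ is even in $p$.

The derivative of $h_\alpha$ is the operator $v\mapsto(va_1+\Lambda b_1)_z$. It has order $1$, and its principal symbol $\mu=ip\,(a_1+\Lambda\sigma_1)$ is odd in $p$. The complex conjugate operator has principal symbol $\overline{\mu(-p)}=-\overline{\mu(p)}$. So $\NN'_\alpha(\Lambda)$ has the purely imaginary principal symbol $\bar\mu-\mu$.

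It follows that $\NN'_\alpha(\Lambda)+\NN'_\alpha(\Lambda)^*$ has order $0$. This operator is a finite sum of compositions of fixed pseudodifferential operators with multiplications by $\Lambda$, the $a_k$ and their first derivatives. By the symbol calculus, its norm on $L^2$ is bounded by a polynomial in finitely many derivatives of these coefficients. Finally, $\|a_k\|_m\le C(1+\|\Lambda\|_m)^C$ for $m\ge2$, by the boundedness of \eqref{bil}.
\end{proof}

\subsection{Existence of smooth solutions}

We use the standard energy method, cf.\ \cite[Ch.~16]{Taylor}. Let $\Pi$ be the orthogonal projection onto the sum of finitely many eigenspaces of the Laplacian of $g_*$. It commutes with the $Z_i$. On the image of $\Pi$ consider the ordinary differential equation
$$
\p_t\Lambda=\Pi\,\NN_{\alpha(s)}(\Lambda),\qquad \Lambda|_{t=0}=\Pi\Lambda^0 .
$$
Let $W$ run over words in the operators $Z_i$ and $\p_{s_j}$, and put
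$$
E_m(t,s)=\sum_{|W|\le m}\|W\Lambda\|_0^2 .
$$

Fix $m\ge m_1:=\max(8,m_0+1)$ and a word $W$ with $1\le|W|\le m$. By the Leibniz rule,
$$
W\NN_\alpha(\Lambda)=\NN'_\alpha(\Lambda)\,W\Lambda+r_W .
$$
Here $r_W$ is a sum of terms $Q(W_0\alpha;W_1\Lambda,\dots,W_l\Lambda)$ with $\sum_{i\ge 0}|W_i|=|W|$ and $|W_i|\le m-1$ for $i\ge1$.

We estimate each term by \eqref{multi}, putting the norm $\|\cdot\|_1$ on the factor with the longest word. The other words have length at most $m/2$, and $m/2+3\le m-1$. Therefore
$$
\|r_W\|_0\le C_m\,(1+E_{m-1})^C\,E_m^{1/2}.
$$
By \eqref{multi}, the same bound holds for $\|\NN_\alpha(\Lambda)\|_0$, which takes care of the empty word. Since $\Pi W\Lambda=W\Lambda$, Lemma \ref{skew} now gives
\begin{equation}\label{energy}
|\p_tE_m|\le C_m\,(1+E_{m-1})^C\,E_m\qquad(m\ge m_1).
\end{equation}
The constants do not depend on $\Pi$ or on $s$, and $E_m(0,s)\le\|\Lambda^0\|_m^2$.

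Take first $m=m_1$ and use $E_{m-1}\le E_m$. Then \eqref{energy} shows that the solutions exist, with $E_{m_1}$ bounded, on an interval $|t|\le t_0$ independent of $\Pi$ and $s$. For $m>m_1$, inequality \eqref{energy} is linear in $E_m$. By induction and Gronwall's lemma, every $E_m$ is bounded on the same interval. The equation then bounds the derivatives in $t$ as well.

Let $\Pi$ tend to the identity. By the Arzel\`a--Ascoli theorem, a subsequence converges with all derivatives to a solution of \eqref{flow} with initial value $\Lambda^0$. After decreasing $t_0$, it is positive. In the non-orientable case all the approximations are $\tau$-invariant by Remark \ref{tau}, and so is the limit.

\subsection{The real-analytic case}

For $\rho>0$ let $\mathcal B_\rho$ be the Banach space of sections with finite norm
$$
|v|_\rho=\sum_{m\ge0}\frac{\rho^m}{m!}\,\max_{|W|=m}\|Wv\|_2 ,
$$
where $W$ now runs over words in the $Z_i$ only. A section is real-analytic if and only if it lies in some $\mathcal B_\rho$. If $g$ is analytic, then so is $\Lambda^0$.

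By the Leibniz rule, the maps \eqref{bil} and the product are bounded bilinear maps on $\mathcal B_\rho$, uniformly in $\rho$. So $\Lambda\mapsto\Lambda a_1$ is a bounded polynomial map on $\mathcal B_\rho$. The remaining derivative maps $\mathcal B_\rho$ to $\mathcal B_{\rho'}$ with norm at most $C/(\rho-\rho')$, for $\rho'<\rho\le1$.

Thus $\NN_\alpha$ maps a ball around $\Lambda^0$ in $\mathcal B_\rho$ to $\mathcal B_{\rho'}$, with bound and Lipschitz constant at most $C/(\rho-\rho')$. Under exactly these hypotheses, the abstract Cauchy--Kovalevskaya theorem \cite{Nis} gives a unique solution for small $t$. We apply it to the complexified equation, with $t$ and $s$ complex. The successive approximations are holomorphic in $(t,s)$, so the solution is analytic in all variables. By uniqueness, for real $(t,s)$ it is real, and it is $\tau$-invariant in the non-orientable case. Theorem \ref{exist} is proved. \qed

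\section{Proof of Theorem \ref{rank}}\label{s4}

In this section $\Lambda=\Lambda^0$ is fixed. We use two observations.

\begin{itemize}
\item[(A)] Let $M$ be orientable, and suppose that the complex-linear map $\alpha\mapsto h_\alpha$ is injective. Then $\alpha\mapsto\NN_\alpha(\Lambda)$ has infinite rank. Indeed, if the real parts of all the $h_\alpha$ lie in a real vector space $V$, then all the $h_\alpha$ lie in $V+iV$.

\item[(B)] Suppose that $\alpha\mapsto\NN_\alpha(\Lambda)$ has finite rank on $\HH(M)$. Then, for all large odd $n$, every element of $\HH_n\cap\HH(M)$ is the top component of some $\alpha$ in the kernel. By \eqref{Xu}, it is the coefficient of $p^n$ in the real polynomial integral $u_\alpha+\overline{u_\alpha}$ of degree $n$.
\end{itemize}

\subsection{The sphere}

Suppose $h_\alpha=0$ and $\alpha\ne0$. Then $u_\alpha$ is a nonzero polynomial integral that contains only positive powers of $p$. Let $a_jp^j$ be its lowest term. By \eqref{X}, $D_ja_j=0$, that is, $(\Lambda^ja_j)_z=0$. So $\Lambda^j\bar a_j\,dz^j$ is a nonzero holomorphic differential of order $j\ge1$ on the sphere. There is no such differential, so (A) applies.

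\begin{Rem}
For the round metric, $\alpha\mapsto h_\alpha$ commutes with rotations. Being injective, it maps $\HH_n$ onto the spherical harmonics of degree $n$. So Theorem \ref{exist} produces a family of Zoll metrics tangent to any finite sum of odd harmonics. Guillemin \cite{Gui} obtained such families for all odd functions, by the Nash--Moser method.
\end{Rem}

\subsection{Two polynomial integrals on the torus are related algebraically}

The next lemma uses the ellipticity of $X$ at non-real momenta. Ellipticity was used in a similar way by Bialy and Mironov \cite{BM}.

\begin{Lemma}\label{curve}
Let $F$ and $F'$ be polynomial integrals on the torus, and let $F$ have a pole at $p=\infty$. There are rational functions $U,V$ of one variable and $Y$ of two variables, independent of $x\in T^2$, with the following property. For every $x$,
$$
w_x=Y\bigl(F(x,\cdot),F'(x,\cdot)\bigr)
$$
is a nonconstant rational function of $p$, and
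$$
F(x,\cdot)=U\circ w_x,\qquad F'(x,\cdot)=V\circ w_x .
$$
\end{Lemma}

\begin{proof}
The top coefficient of $F$ is a nonzero constant. So for every sufficiently large $c\in\C$, the equation $F(x,p)=c$ has a simple root $p(x)$ that is smooth on $T^2$ and satisfies $|p|^2>\Lambda$.

Differentiating $F(x,p(x))=c$ and using $XF=0$, we get $p\,p_{\bar z}+(\Lambda/p)\,p_z=\Lambda_z$. Hence $f(x)=F'(x,p(x))$ satisfies
$$
p\,f_{\bar z}+\frac{\Lambda}{p}\,f_z=XF'=0 .
$$
Integration by parts on the torus gives
$$
0=\int\bigl(|f_z|^2-|f_{\bar z}|^2\bigr)=\int\Bigl(1-\frac{\Lambda^2}{|p|^4}\Bigr)|f_z|^2 .
$$
So $f$ is constant.

For each $x$, the map $p\mapsto(F(x,p),F'(x,p))$ parametrizes an irreducible algebraic curve in $\C^2$. We have shown that all these curves have infinitely many points in common, one for each large $c$. So they coincide. By L\"uroth's theorem, the common curve has a birational parametrization $(U,V)$. Let $Y$ be its inverse.
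\end{proof}

\subsection{The torus}

Suppose $h_\alpha=0$ for some $\alpha\ne0$, with top component $\alpha_n$. By (A), it suffices to show that $g$ is flat. Apply Lemma \ref{curve} to the integrals
$$
F=u_\alpha=\alpha_np^n+\dots+a_1p,\qquad
F'=\overline{u_\alpha}=\bar a_1\Lambda p^{-1}+\dots+\bar\alpha_n\Lambda^np^{-n}.
$$
The only pole of $F(x,\cdot)$ is $\infty$, and the only pole of $F'(x,\cdot)$ is $0$. Since $w_x$ is surjective, $U$ and $V$ have one pole each, and these two poles differ. After a M\"obius change of the parameter, they are $\infty$ and $0$ respectively.

Then $w_x$ has its only pole at $\infty$ and its only zero at $0$, so $w_x=\lambda(x)p^d$. Both poles of $U$ and $V$ have order $n/d$. Let $U_0$ and $V_0$ be the leading coefficients at these poles. Comparing the extreme coefficients, we obtain
$$
\alpha_n=U_0\,\lambda^{n/d},\qquad \bar\alpha_n\Lambda^n=V_0\,\lambda^{-n/d}.
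$$
Hence $|\alpha_n|^2\Lambda^n=U_0V_0$. So $\Lambda$ is constant and $g$ is flat.

\subsection{The Klein bottle}

Suppose the rank is finite. By (B), for some odd $n$ there are real $\tau$-invariant integrals $F$ and $F'$ on the covering torus, with poles of order $n$ and $n+2$ respectively at both $p=0$ and $p=\infty$. Apply Lemma \ref{curve}. The functions $U$ and $V$ have the same set of poles, namely $\{w_x(0),w_x(\infty)\}$.

If this set has two points, we move them to $0$ and $\infty$. Then $w_x=\lambda(x)p^{\pm d}$. As in the case of the torus, the product of the two extreme coefficients of $F$ does not depend on $x$. This product is a nonzero constant multiple of $\Lambda^n$. So $g$ is flat, and a flat Klein bottle has a nonzero Killing vector field.

If the set has one point, we move it to $\infty$. Then $U$ and $V$ are polynomials, and $w_x$ is a Laurent polynomial with poles at $0$ and $\infty$. The orders of these poles divide both $n$ and $n+2$, so they equal $1$:
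$$
w_x=\lambda(x)\,p+\mu(x)+\nu(x)\,p^{-1},\qquad\lambda\ne0 .
$$
The coefficients are smooth, because locally they can be recovered from the values of $Y(F,F')$ at three generic values of $p$. Being a rational function of $F$ and $F'$, the function $w$ is a $\tau$-invariant integral. So is its odd part, which equals $\lambda p+(\nu/\Lambda)\bar p$ on $\Sigma$. The real or the imaginary part of the latter is a nonzero integral linear in momenta, that is, a Killing vector field on the Klein bottle.

In both cases $g$ is exceptional.

\subsection{The projective plane}

Suppose the rank is finite. We show that all geodesics of the covering sphere are closed. By \eqref{pries}, this implies that $g$ is exceptional.

Let $F$ and $F'$ be polynomial integrals. The $2$-forms $dF\wedge dF'$ and $d\theta$ on $\Sigma$ are invariant under the geodesic flow, and both have $X$ in their kernel. So $dF\wedge dF'=J\,d\theta$ for some integral $J$. Comparing the coefficients of $dp\wedge dz$, we find
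$$
J=F_pF'_z-F_zF'_p .
$$
In particular, $J$ is a Laurent polynomial in $p$.

Fix $x\in S^2$ and a large odd $n$. By (B), after taking complex linear combinations, every element of $\HH_n$ is the top coefficient of a polynomial integral. Choose $F$ and $F'$ with top coefficients $a,b\in\HH_n$ such that
$$
a(x)\ne0,\qquad b(x)=0,\qquad b_z(x)\ne0 .
$$
The coefficient of $p^{2n-1}$ in $J$ is $n(ab_z-a_zb)$, which is nonzero at $x$. So $J$ does not vanish identically on the fibre $\Sigma_x$. By bilinearity, we can replace $F$ and $F'$ by suitable real or imaginary parts and keep this property. Then $J$ has only finitely many zeros on the circle $\Sigma_x$.

Take a point of $\Sigma$ at which $J\ne0$. Its orbit is a connected component of the one-dimensional manifold $\{F=c,\ F'=c',\ J\neq0\}$. Since $J$ is constant along the orbit, this component is compact, so the orbit is periodic.

Near this orbit $(F,F')$ is a submersion, so the nearby orbits form a smooth family of circles. Their periods are the integrals of $\theta$ over them. These are all equal by Stokes' theorem, because $d\theta$ vanishes on any surface made of orbits.

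Thus the period is constant on each of the finitely many arcs of $\Sigma_x\setminus\{J=0\}$. By continuity, the orbits through the endpoints of these arcs are periodic too. So all geodesics through $x$ are closed, and $x$ was arbitrary. Theorem \ref{rank} is proved. \qed

\end{document}
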